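# The Cohen–Macaulay Property of Crystalline Deformation Rings in All Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd prime $p$, every weight $k\ge2$ and every $\bar r:G_{\mathbf Q_p}\to \mathrm{GL}_2(\mathbf F)$, we decide whether the crystalline deformation ring of $\bar r$ in weight $k$ is Cohen–Macaulay. It fails to be so exactly when $\bar r$ is unramified, or when $\bar r$ is irreducible of Serre weight $p$ and $k\equiv1 \pmod{p^2-1}$. The proof combines patched coherent cohomology with an analysis of the Frobenius operator modulo powers of $p$ on a supersingular disc.

## 1. Introduction

This paper determines which two-dimensional crystalline deformation rings of $G_{\mathbf Q_p}$ are Cohen–Macaulay. We first fix notation.

Let $p$ be an odd prime, and let $\mathcal O$ be the ring of integers of a finite extension of $\mathbf Q_p$, with uniformizer $\varpi$ and residue field $\mathbf F$. Take $\bar r:G_{\mathbf Q_p}\to\mathrm{GL}_2(\mathbf F)$, an integer $k\ge2$, and a crystalline character $\psi$ of Hodge–Tate weight $k-1$ lifting $\det\bar r$. The cyclotomic character has weight $1$.

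We write $R_{\bar r}(k)=R^{\Box,\psi}_{\bar r}(k)$ for Kisin's ring [Ki1] of crystalline lifts with weights $\{0,k-1\}$ and determinant $\psi$. It is $\mathcal O$-flat, and is zero or equidimensional of dimension $5$. The zero ring counts as Cohen–Macaulay. Let $\alpha_p\in R_{\bar r}(k)[1/p]$ be the trace of crystalline Frobenius.

### 1.1. Main Theorems

The Cohen–Macaulay property is the local input for integral $R=\mathbb T$ theorems; see [HP, §8]. Hu and Paškūnas [HP, Theorem 7.5] proved it for $k\le 2p+1$ and $\bar r$ with scalar endomorphisms, apart from one case at $p=3$. Bao extended the range as follows [Bao, Theorem 1.1.2]. Here $k(\bar r)\le p^2-1$ is the Serre weight.

**Theorem 1.1.1 (Bao).** *Suppose that $\bar r$ is semisimple, or is an extension of two characters whose ratio is neither trivial nor cyclotomic nor inverse cyclotomic. Then $R_{\bar r}(k)$ is Cohen–Macaulay for $k(\bar r)\le k<pk(\bar r)$.*

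In the other direction, $R_{\bar r}(p)$ is not Cohen–Macaulay for unramified $\bar r$; see [Sa] and [Bao, Remark 1.1.4]. That remark raises the question of ramified $\bar r$ in weights $k\ge pk(\bar r)$. We settle all cases. Let $\epsilon_2$ be a fundamental character of level two.

**Theorem 1.1.2.** *Let $p$ be odd, and let $\bar r$, $k\ge 2$ and $\psi$ be arbitrary as above. The ring $R_{\bar r}(k)$ fails to be Cohen–Macaulay if and only if*

1. *$\bar r$ is unramified, or*
2. *$k\equiv1\pmod{p^2-1}$ and $\bar r|_{I_p}\cong\epsilon_2^{p-1}\oplus\epsilon_2^{1-p}$.*

We call $(\bar r,k)$ *exceptional* in these two cases. Both force $k\equiv1\pmod{p-1}$. Our second result describes the failure more closely. It involves an explicit integer $n_k\ge0$, defined under Notation and Conventions.

**Theorem 1.1.3.** *Let $\bar r$ be semisimple, and put $R=R_{\bar r}(k)$ and $R'=R+p^{n_k}R[\alpha_p]$. Then $R'$ is Cohen–Macaulay.*

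1. *If $(\bar r,k)$ is not exceptional, then $R'=R$.*
2. *If $(\bar r,k)$ is exceptional, then $R'/R$ is nonzero of dimension at most $3$, and $R$ is not Cohen–Macaulay. For unramified $\bar r$, the support of $R'/R$ consists of unramified lifts in characteristic $p$.*

As in [Bao], the prime $2$ is not treated.

### 1.2. Overview of the Proof

We start from Emerton's construction, carried out in [Bao]. It obtains $R[\alpha_p]/R$ by patching the quotients $C_Q=\mathbb T_Q/\mathbb T_Q^p$ of full Hecke algebras by prime-to-$p$ Hecke algebras. Bao identifies $C_Q/\varpi$ with the dual of the mod-$p$ forms in the image of $V:q\mapsto q^p$, and deduces Theorem 1.1.1 from the vanishing of this space.

In large weight $C_Q$ is nonzero, and we compute its layers $p^{n-1}C_Q/p^nC_Q$. They are governed by local conditions at the supersingular points. For $n\le n_k$ these conditions admit all forms of some weight between $2$ and $p$, which makes the layer free over the Taylor–Wiles group ring modulo $p$. For $n=n_k+1$ nothing survives outside the two exceptional cases.

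To find the local conditions we use the Gross–Hopkins periods as coordinates near a circle inside the supersingular disc, where differentiation makes $V$ almost diagonal. Finally, we pass from semisimple to arbitrary $\bar r$ on the Emerton–Gee stack.

Section 2 collects background, and Section 3 contains the analysis of $V$. Section 4 carries out the patching, and Section 5 proves the main theorems.

### Notation and Conventions

Put $W=W(\overline{\mathbf F}_p)$ and $K=W[1/p]$, and normalize $v(p)=1$. We write $m^{\underline i}=m(m-1)\cdots(m-i+1)$, and $[x^j]f$ for the coefficient of $x^j$ in $f$. For $m\in\mathbf Z$ set
$$w(m)=k-(p-1)m,\qquad i(m)=\min\{i\ge0: pm-(p+1)i<k\},$$
$$E(m)=p^{i(m)}m^{\underline{i(m)}},\qquad h(m)=v\big(m^{\underline{i(m)}}\big),\qquad e(m)=i(m)+h(m).$$
Let $\nu$ be the integer with $2\le w(\nu)\le p$. We say that $k$ has

- *type I* if $k\not\equiv1\pmod{p-1}$;
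- *type II* if $k\equiv1\pmod{p-1}$ but $k\not\equiv 1\pmod{p^2-1}$;
- *type III* if $k\equiv1\pmod{p^2-1}$.

Put $n_k=e(\nu)$ in types I and II, and $n_k=e(\nu)-1$ in type III.

Both theorems are unaffected by enlarging $\mathcal O$. They are also unaffected by changing $\psi$, since for odd $p$ this amounts to an unramified twist.

## 2. Preliminaries

### 2.1. Modular Forms

We follow [Ka]. Let $X=X_1(N')_W$, with $N'\ge5$ prime to $p$, and put $M_w(B)=H^0(X_B,\omega^w)$. For $w\ge2$ we have $H^1(X_{\overline{\mathbf F}_p},\omega^w)=0$, and $M_w$ commutes with base change.

Let $\mathcal V$ be the space of sections of $\omega^k$ on the formal ordinary locus, which is affine. The Frobenius operator $V:\mathcal V\to\mathcal V$ acts by $q\mapsto q^p$ and commutes with the diamond operators and the Hecke operators away from $p$. A form $f\in M_k(W/p^n)$ lies in $V(\mathcal V/p^n)$ exactly when its $q$-expansion is a series in $q^p$, for then $f=VUf$.

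Multiplication by $A^m$, where $A$ is the Hasse invariant, identifies $M_{w(m)}(\overline{\mathbf F}_p)$ with the elements of $\mathcal V/p$ of order at least $m$ at every supersingular point.

### 2.2. The Supersingular Discs

Let $\mathcal F_u$ be the formal group over $\mathbf Z_p[[u]]$ with logarithm $\sum l_nY^{p^n}$, where
$$l_{-1}=0,\qquad l_0=1,\qquad pl_n=u^{p^{n-1}}l_{n-1}+l_{n-2}.$$
Over $W[[u]]$ it is the universal deformation of the height two group with $[p](Y)=Y^{p^2}$; see [GH].

Identify this group with the formal group at a supersingular point $s$. This gives $\widehat{\mathcal O}_{X,s}=W[[u]]$ and a generator $dY$ of $\omega$, for which $A=u$. Twisting by Frobenius gives such coordinates at the image $s'$ of $s$ under Frobenius.

Let $\mathcal E$ be the $p$-adic completion of $W((u))$. If a form has expansion $g\in\mathcal E$ at $s'$, its image under $V$ has expansion
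$$Vg=\lambda^{-k}\,g(\phi)$$
at $s$. Here $\phi\equiv u^p\pmod p$ is the parameter of the quotient by the canonical subgroup, and $\lambda\equiv u\pmod p$ is the derivative of the dual isogeny. By the theory of the canonical subgroup [Ka, Chapter 3], both series converge and keep this meaning on $0<v(u)<1/(p+1)$, where $v(\phi(u))=pv(u)$.

The Gross–Hopkins periods [GH, §25] are $\varphi_0=\lim P_{2n}$ and $\varphi_1=\lim P_{2n+1}$, where $P_{2n}=p^nl_{2n}$ and $P_{2n-1}=p^nl_{2n-1}$. They converge on the open unit disc.

Put $r_0=1/(p^2+p)$. Let $\mathcal U_c$ be the multiplicative group of series $1+\sum_{j>0} a_jz^j$ in $z^{p+1}$ with $v(a_j)\ge-cj$. The set $z\,\mathcal U_c$ is a group under composition.

**Lemma 2.2.1.**

1. *We have $\varphi_1\in u\,\mathcal U_{r_0}$, $\varphi_1=u+O(u^{p^2})$, $\varphi_0\in1+p^{-1}u^{p+1}\mathcal U_{r_0}$ and $\varphi_0\varphi_1'-\varphi_0'\varphi_1\in\mathcal U_0$.*
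2. *We have $\lambda\,\varphi_0(\phi)=\varphi_1$ and $\lambda\,\varphi_1(\phi)=p\varphi_0$.*

*Proof.* The first three claims follow by induction from
$$P_{2n+1}=P_{2n-1}+u^{p^{2n}}P_{2n},\qquad P_{2n+2}=P_{2n}+p^{-1}u^{p^{2n+1}}P_{2n+1}.$$
The polynomials $p^nP_{2n}$ and $p^nP_{2n+1}$ are integral. The Wronskian of $(P_0,P_1)$ is $1$. Each later step changes it by $u^{p^{2n}-1}(p^nP_{2n})^2$ or by $-u^{p^{2n+1}-1}(p^nP_{2n+1})^2$. This proves (1).

For (2), evaluate at a point of the annulus over a finite extension of $K$. The dual isogeny $\alpha:\mathcal F_{\phi(u)}\to\mathcal F_u$ reduces to $Y^p$. Hence
$$\lambda\log_{\phi(u)}(Y)-\log_u(Y^p)=\log_u\big(\alpha(Y)-_{\mathcal F_u}Y^p\big)$$
has bounded coefficients. So $\lambda\, l_n(\phi(u))-l_{n-1}(u)$ is bounded. Multiply by $p^{\lceil n/2\rceil}$ and let $n\to\infty$ through even and through odd values. ∎

We use the coordinate $x=\varphi_1(u)$ near $s$ and $t=\varphi_1(u)/\varphi_0(u)$ near $s'$. By the lemma, $\phi$ becomes $t=\Phi(x)$, where
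$$\Phi(x)=\frac px+x^p\beta(x),\qquad \beta\in\mathcal U_{r_0},\qquad \theta:=\frac p{\Phi'}\in-x^2\,\mathcal U_{r_0}. \tag{2.2.2}$$
Moreover,
$$x^k\,Vg=G(\Phi(x))\quad\text{for }G(t)=\varphi_0^k\,g, \tag{2.2.3}$$
$$\varphi_0^ku^m=t^m\Big(1+\frac{m+k}p\,t^{p+1}+\cdots\Big)\in t^m\,\mathcal U_{1/(p+1)}. \tag{2.2.4}$$
In particular, $V(u^m)$ involves only exponents congruent to $pm-k$ modulo $p+1$.

**Lemma 2.2.5.** *A form $f\in M_p(\overline{\mathbf F}_p)$ satisfies $T_pf\in A\,M_1(\overline{\mathbf F}_p)$ if and only if its expansion at every supersingular point has $f'(0)=0$.*

*Proof.* Identify $\omega^2$ with $\Omega^1(\text{cusps})$, and let $\mathcal C$ be the Cartier operator. Choose a rational section $z$ of $\omega^{2-p}$ with a simple pole at $s$. For a rational section $f$ of $\omega^p$, define $f^\flat$ by $\mathcal C(z^pA^{p-2}f)=zf^\flat$. If $f=\sum a_nq^n$, then $f^\flat=\sum a_{pn}^{1/p}q^n$. Thus for holomorphic $f$, the form $f^\flat$ is a Galois conjugate of $T_pf$.

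Suppose $f$ is regular at $s$. Then $f^\flat$ vanishes at $s$ exactly when $z^pA^{p-2}f$ has residue zero. Since $z^pA^{p-2}$ has a double pole, this residue is $c_0f'(0)+c_1f(0)$ with $c_0\neq0$. For a local generator $y$ of $\omega$ we have $(y^p)^\flat=Ay$, so $c_1=0$. ∎

### 2.3. Galois Representations

We need a version of [Bao, Remark 1.2.3] with control of the ramification.

**Lemma 2.3.1.** *Let $\bar r$ be semisimple. After enlarging $\mathbf F$, it is the restriction of an odd $\bar\rho:G_{\mathbf Q}\to\mathrm{GL}_2(\mathbf F)$ that is absolutely irreducible on $G_{\mathbf Q(\zeta_p)}$ and has conductor $N\ge5$. We can arrange that each prime $\ell\mid N$ satisfies $\ell\not\equiv1\pmod p$, with $\bar\rho|_{I_\ell}$ the sum of $1$ and a tame character.*

*Proof.* Choose $F=\mathbf Q(\sqrt{-D})$ with $p$ split if $\bar r$ is reducible and inert otherwise. We require $D\ge7$, $D\equiv3\pmod4$, and that no prime factor of $D$ is $1$ modulo $p$. For $p\ge5$ we can take $D$ prime, and for $p=3$ we take $11$ or $55$. Then $\bar r$ corresponds to a character $\xi_p$ of $(F\otimes\mathbf Q_p)^\times$, killed by an even integer $n$ prime to $p$.

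Put $\Gamma=\mathcal O_F[1/p]^\times$ and $F'=F(\zeta_{2n})$. For each class in $\Gamma/\Gamma^{2n}$ that is not a $2n$-th power in $F'$, choose a split prime $\mathfrak l\mid\ell$ of $F$ modulo which it is not a $2n$-th power, with $\ell\not\equiv1\pmod p$. Chebotarev's theorem allows this, because $\zeta_p\notin F'$ and no group is a union of two proper subgroups. Add four split primes with $\ell\equiv3\pmod 4$ and $\ell\not\equiv1\pmod p$. Take all the $\ell$ distinct and prime to $2np$.

Suppose $y\in\Gamma$ is $1$ modulo every $\mathfrak l$. Then $y$ is a $2n$-th power in $F'$. By Sah's lemma, $H^1(F'/F,\mu_{2n})$ is killed by $\#\mu(F)=2$, so $y\in\pm F^{\times n}$. The primes $\ell\equiv3\pmod4$ force the plus sign, and so $\xi_p(y)=1$.

Hence some character $\xi'$ of $\prod(\mathcal O_F/\mathfrak l)^\times$ agrees with $\xi_p^{-1}$ on $\Gamma$. As $\Gamma$ has three generators, we may multiply $\xi'$ by a quadratic character to make it nontrivial. Then $\xi_p\xi'$ extends to an idele class character $\xi$ unramified elsewhere. Take $\bar\rho=\mathrm{Ind}\,\xi$. It is irreducible on $G_{\mathbf Q(\zeta_p)}$ because $\xi/\xi^c$ is ramified at some $\mathfrak l$. ∎

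### 2.4. Hecke Modules and Hecke Algebras

Fix such a $\bar\rho$. Let $Q$ be a set of Taylor–Wiles primes, let $N'=N\prod_{q\in Q}q$, and let $\Delta_Q$ be the Sylow $p$-subgroup of $(\mathbf Z/N')^\times$. It acts freely on $X$.

Let $\mathfrak m$ be the maximal ideal, away from $Np$, given by $\bar\rho$ and by a choice of eigenvalue of $\bar\rho(\mathrm{Frob}_q)$ for each $q\in Q$. Let $\mathbb T_Q$ be the full Hecke algebra of the cuspidal module $M_k(\mathcal O)_{\mathfrak m}$. The pairing $a_1(Tf)$ makes it the dual of that module. Let $\mathbb T^p_Q$ be the subalgebra generated by the operators away from $p$, and put $C_Q=\mathbb T_Q/\mathbb T_Q^p$.

We use three known facts.

- **(F1)** If $M_1(\overline{\mathbf F}_p)_{\mathfrak m}\ne0$, then $\bar r$ is unramified. Moreover, the deformation of $\bar\rho$ over the Hecke algebra of this space is unramified at $p$. See [Wi], and [CG, Theorem 3.11] for the general case including scalar Frobenius.
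- **(F2)** An eigenform in $M_p(\overline{\mathbf F}_p)_{\mathfrak m}$ has $a_p=0$ if and only if $\bar r|_{I_p}\cong\epsilon_2^{p-1}\oplus\epsilon_2^{1-p}$. This is due to Deligne and Fontaine; see [Ed, Theorems 2.5, 2.6].
- **(F3)** The representation $\bar\rho$ arises from a Katz eigenform of level $N$ and weight $k(\bar r)$ [Ed, KW]. This weight is $1$ for unramified $\bar r$, and $p$ for $\bar r$ as in (F2).

## 3. The Frobenius Operator Modulo Powers of $p$

For $n\ge0$ put
$$\mathcal N_n=\{g\in\mathcal E: Vg\in W[[u]]+p^n\mathcal E\},$$
and let $\Lambda_n$ be its image in $\overline{\mathbf F}_p((u))$. The main result of this section is the following.

**Theorem 3.0.1.** *We have $\Lambda_{n_k}\supseteq u^\nu\overline{\mathbf F}_p[[u]]$. Moreover,*

- *in type I, $\Lambda_{n_k+1}\subseteq u^{\nu+1}\overline{\mathbf F}_p[[u]]$;*
- *in type II, $\Lambda_{n_k+1}=u^{\nu+1}\overline{\mathbf F}_p[[u]]$;*
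- *in type III, $\Lambda_{n_k+1}=\overline{\mathbf F}_p\,u^\nu\oplus u^{\nu+2}\overline{\mathbf F}_p[[u]]$.*

The spaces $\mathcal N_n$ and $\Lambda_n$ are graded by the exponent modulo $p+1$. Since $\phi^{p^{n-1}}\equiv u^{p^n}\pmod{p^n}$, the space $\Lambda_n$ contains all series of sufficiently large order. It therefore suffices to study
$$d(m)=\sup\{n:\Lambda_n\text{ contains a series of order exactly }m\}.$$

### 3.1. Some Combinatorics

For $pm\ge k$ we have $m-i(m)=\lfloor(m+k-1)/(p+1)\rfloor$. Hence, for such $m$,
$$\big(i(m+1)-i(m),\ h(m+1)-h(m)\big)=\begin{cases}\big(0,\ v(m+1)-v(m+k)\big)&\text{if }p+1\mid m+k,\\ \big(1,\ v(m+1)\big)&\text{otherwise.}\end{cases}\tag{3.1.1}$$
Call a pair $m<m'$ *admissible* if $w(m)\ge1$ and $w(m')\le p$. Call it *defective* if in addition $h(m')<h(m)$.

**Lemma 3.1.2.** *Let $(m,m')$ be defective. Then $pm\ge k$ and $h(m')=h(m)-1$. There is a multiple $a$ of $p+1$ with*
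$$a-p\le m<a\le m'<a+p,\qquad m\le a-w(a)<m',$$
*and $(m,m']$ contains no multiple of $p$ other than possibly $a$. Moreover $a\in\{\nu,\nu+1,\nu+2\}$, and $a\ne\nu+2$ in type I.*

*Proof.* As $h(m)>0$, we have $pm\ge k$. Let $\mathcal A$ be the set of multiples $a$ of $p+1$ such that $b=pa-k=a-w(a)$ lies in $[m,m')$. By (3.1.1),
$$h(m')-h(m)=\sum_{m<j\le m'}v(j)-\sum_{a\in\mathcal A}\big(v(a)+1\big).$$

We claim that $\mathcal A\subseteq(m,m']$. If $w(a)\le0$, then $m<a\le b$. If $w(a)=1$, then $a=b+1$. If $w(a)\ge2$, then $b<a\le\nu\le m'$.

So $h(m')-h(m)=\sum v(j)-\#\mathcal A$, where the sum is over $j\in(m,m']\setminus\mathcal A$. If $\#\mathcal A\ge2$, then $m'-m>(\#\mathcal A-1)p(p+1)$. The interval then contains at least $(\#\mathcal A-1)p\ge\#\mathcal A$ multiples of $p$ not divisible by $p+1$, and the pair is not defective.

Thus $\mathcal A=\{a\}$ and the sum vanishes. This gives all the displayed inequalities. They imply $2-p\le w(a)\le p$, which gives the last assertion. ∎

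### 3.2. Differentiating the Principal Part

Put $\delta=1/10$ and $r=(1+\delta)r_0$. The estimates of this subsection also hold for $\delta=1/8$.

Let $v_r$ be the Gauss valuation on Laurent series convergent on $v(x)=r$. Write $f\approx f_1$ if $v_r(f-f_1)\ge v_r(f_1)+\delta/p$. Elements of $\mathcal U_{r_0}$ are $\approx1$. Since $p\ge3$,
$$1-(2p+2)r\ge\delta/p. \tag{3.2.1}$$
Let $\Theta=p\,d/dt=\theta\,d/dx$. Put $0^*=0$. For $i\ge1$ let $i^*=i+\lfloor(i-1)/(p-1)\rfloor$, which is the $i$-th positive integer prime to $p$.

**Lemma 3.2.2.** *If $y\approx \pm x^j$ with $j\equiv1\pmod p$, then $\Theta^iy\approx c_i\,x^{j+(p+1)i^*-pi}$ with $c_i\in W^\times$, for all $i\ge0$.*

*Proof.* For $i\le p-1$ this follows from $\theta\approx-x^2$, as $j,\dots,j+p-2$ are units.

Write $\Theta^p=\sum_{n=1}^pb_n(d/dx)^n$. Each $b_n$ is a universal integral polynomial of degree $p$ in $\theta$ and its derivatives, with $p-n$ derivatives in each monomial. We have $b_p=\theta^p$. For $1<n<p$ the coefficients of $b_n$ are divisible by $p$, because the $p$-th power of a derivation in characteristic $p$ is a derivation. Also $(d/dx)^p$ is divisible by $p$. Hence
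$$\Theta^p=\gamma\,\Theta+D,\qquad v_r(Df)\ge1+pr+v_r(f),$$
where $\gamma=b_1/\theta$.

Apply this to $\Phi$. As $\Theta\Phi=p$, we get $p\gamma=-D\Phi$. Since $v_r(\Phi')=1-2r$, the terms of $D\Phi$ with $1<n<p$ have valuation at least $2+(p-1)r$. Since $\Phi\approx x^p$, the term with $n=p$ is $\approx-p!\,x^{2p}$, and it dominates. So $\gamma\approx(p-1)!\,x^{2p}$.

Now put $y_i=\Theta^iy$, so that $y_{i+p}=\gamma y_{i+1}+Dy_i$. By induction, $v_r(y_{i+1})\le v_r(y_i)+(p+2)r$. Then (3.2.1) gives $y_{i+p}\approx\gamma y_{i+1}$. This proves the lemma, because $(i+p)^*=(i+1)^*+p$. ∎

Fix a residue class $\mathcal B$ modulo $p+1$. For $m\in\mathcal B$ put $\sigma(m)=pm-(p+1)i(m)^*$.

The map $\sigma$ is a bijection from $\mathcal B$ onto the integers less than $k$ in the class $p\mathcal B$ modulo $p+1$. Indeed, the $m$ with $pm<k$ give the multiples of $p$. If $m$ is the $n$-th element of $\mathcal B$ with $pm\ge k$, then exactly $n$ of the numbers $pm-(p+1)j$ with $0\le j<i(m)$ are multiples of $p$. So $\sigma(m)$ is the $n$-th largest element of the target prime to $p$. In particular, $\sigma$ is decreasing for $pm\ge k$.

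Define
$$\ell_m(f)=[x^{p(m-i(m))}]\,\Theta^{i(m)}f.$$
This functional kills power series divisible by $x^k$, because $p(m-i(m))<k+i(m)$.

Let $\mathcal E^\dagger\subset\mathcal E$ consist of the series that also converge on $v(u)=pr$. As $pr>1/(p+1)$, formula (2.2.3) holds on $v(x)=r$ for such series. Take $g=\sum_{m\in\mathcal B}g_mu^m\in\mathcal E^\dagger$, and define three further sequences by
$$\varphi_0^kg=\sum G_mt^m,\qquad z_m=\ell_m(x^kVg),\qquad Vg\equiv\sum\rho_mu^{\sigma(m)-k}\pmod{W[[u]]}.$$
They satisfy linear equations
$$G=\mathsf Tg,\qquad z=\mathsf MG,\qquad z=\mathsf H\rho, \tag{3.2.3}$$
where $\mathsf M_{m',m}=\ell_{m'}(\Phi^m)$ and $\mathsf H_{m',m}=\ell_{m'}(x^ku^{\sigma(m)-k})$.

A *weight* $\eta:\mathcal B\to\mathbf R$ defines the Banach space of sequences $(y_m)$ in $K$ with $v(y_m)+\eta(m)\to\infty$. Its valuation is the minimum of these numbers. For a matrix from weight $\eta$ to weight $\eta'$, the *excess* of a term $\alpha$ in position $(m',m)$ is $v(\alpha)+\eta'(m')-\eta(m)$.

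**Lemma 3.2.4.**

1. *$\mathsf T$ is lower unitriangular, with $v(\mathsf T_{m+(p+1)j,m})\ge-j$ and $\mathsf T_{m+p+1,m}=(m+k)/p$.*
2. *Put $i'=i(m')$ and $J=(p+1)s-p(m-m')$. Then*
$$\mathsf M_{m',m}=\sum_{s\ge0,\ J\ge0}\frac{p^{i'+s}\,m^{\underline{i'+s}}}{s!}\,[x^J]\beta^{m-i'-s}.$$
*From weight $prm+h(m)$ to weight $prm-i(m)$, the $s$-th term has excess at least*
$$s-v(s!)-\frac{(1+\delta)s}{p}+(r-r_0)J.$$
3. *The diagonal entries of $\mathsf H$ are units. For the weight $r\sigma$ on both sides, the other entries have excess at least $\delta/p$.*

*Proof.* Part (1) is (2.2.4).

For (2), use $\Theta^{i'}\Phi^m=p^{i'}m^{\underline{i'}}\Phi^{m-i'}$ and expand (2.2.2) binomially. If $J\ge0$, then $pm-(p+1)(i'+s)\le pm'-(p+1)i'<k$, so $i'+s\ge i(m)$. The $s$-th term therefore has valuation at least $i'+s+h(m)-v(s!)-r_0J$. This is the stated bound.

For (3), put $y=\theta x^{-p(m'-i')-1}$. Integration by parts gives
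$$\ell_{m'}(f)=\pm\operatorname{Res}\big(f\cdot\Theta^{i'}y\cdot dx/\theta\big).$$
By Lemma 3.2.2, $\theta^{-1}\Theta^{i'}y$ is $\approx$ a unit times $x^{-1-\sigma(m')}$. Finally, $x^ku^{\sigma(m)-k}\approx x^{\sigma(m)}$. ∎

The columns of these matrices lie in the relevant Banach spaces. For $\mathsf T$, in weight $prm$, and for $\mathsf M$, this is clear from the bounds. For $\mathsf H$ it follows from (3) with $\delta=1/8$.

### 3.3. Bounds for $d(m)$

Let $\chi:\mathcal B\to\{0,1\}$ be either zero or the indicator function of $\{m\ge m_*\}$, where $m_*\in\mathcal B$ and $p(m_*-p-1)\ge k$. It will compensate for a defective pair. A *cut* is a pair $(m_1,m_2)$ of consecutive elements of $\mathcal B$.

**Proposition 3.3.1.** *Let $(m_1,m_2)$ be a cut and $\tau$ an integer. Suppose that $h+\chi\le\tau$ for $m\le m_1$ in $\mathcal B$, and that $h+\chi\ge\tau$ for $m\ge m_2$ in $\mathcal B$. If $p=3$ and $m_*=m_2$, suppose also that*
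$$\kappa=1+\frac{m_1+k}{18}\cdot\frac{E(m_2)}{E(m_1)}$$
*is a unit. Then for all $j\ge0$:*

1. *$d(m_1-(p+1)j)\le\max\{0,\ i(m_1)-\chi(m_1)+\tau-j\}$;*
2. *$d(m_2+(p+1)j)\ge i(m_2)-\chi(m_2)+\tau+j$, provided $pm_2\ge k$.*

*Proof.* **Step 1: weights.** Put
$$\eta_1=prm-\delta\chi,\qquad\eta_2=\eta_1-i+\chi-\tau,\qquad\eta_3=r\sigma+C.$$
The function $\eta_1$ increases by at least $1$ at each step in $\mathcal B$. Up to a constant,
$$\eta_3-\eta_2=i-\tfrac{1+\delta}p\,i^*-(1-\delta)\chi.$$
This function is non-decreasing. Indeed, $i-\frac{1+\delta}pi^*$ is nonnegative and vanishes for $pm<k$. Once $pm\ge k$, it increases at each step by at least $p-(1+\delta)(p+2)/p>1$.

Choose $C$ so that $\eta_3=\eta_2$ at $m_1$ when proving (1), and at $m_2$ when proving (2). Since $\eta_2+e-\eta_1=h+\chi-\tau$, we get
$$\eta_2+e\le\eta_1\ \text{ and }\ \eta_3\le\eta_2\quad\text{for }m\le m_1,\tag{3.3.2}$$
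with the reverse inequalities for $m\ge m_2$.

**Step 2: a linear system.** Regard (3.2.3) as a system whose data are $(g_m)_{m\ge m_2}$ and $(\rho_m)_{m\le m_1}$. All other coordinates are unknowns. Give the three equations the weights $\eta_1,\eta_2,\eta_3$. Give $g,G,z,\rho$ the weights
$$\eta_1,\qquad\min(\eta_1,\eta_2+e),\qquad\min(\eta_2,\eta_3),\qquad\eta_3.$$
We claim that the system has a unique solution, whose valuation is at least that of the data.

By Lemma 3.2.4, every term of $\mathsf T,\mathsf M,\mathsf H$ has excess at least $\delta/p$, apart from the following terms, which have excess at least $0$:

- the diagonal terms $1$, $E(m)$ and $\mathsf H_{m,m}$;
- if $\chi\neq0$, the entry $\mathsf T_{m_*,m_*-p-1}$;
- if $\chi\ne0$ and $p=3$, the term $E(m_*)/6$ of $\mathsf M_{m_*-4,m_*}$, which has $s=3$.

To check this for $\mathsf T$, note that the $j$-th subdiagonal has excess at least $j\delta$, and that $\chi$ costs $\delta$ when $m<m_*\le m'$. For $\mathsf M$, a term with $s=0$ and $J>0$ has $(r-r_0)J\ge\delta/p$. For $s\ge1$, the bound of the lemma is at least
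$$s\Big(1-\frac1{p-1}-\frac{1+\delta}p\Big)+\frac1{p-1}>\frac12.$$
Here $\chi$ costs $1-\delta$, and only when $m'<m_*\le m$. In that case $s\ge p$, and the bound is at least $1$ unless $p=s=3$, when it is $1-\delta$.

Keep only the listed terms. Solve the three equations of index $m$ for $g_m,G_m,z_m$ respectively if $m\le m_1$, and for $G_m,z_m,\rho_m$ respectively if $m\ge m_2$. These pivots have excess $0$ by (3.3.2).

The reduced system splits into $3\times3$ blocks and, if $\chi\ne0$, one $6\times6$ block. All blocks are triangular after reordering, unless $p=3$ and $m_*=m_2$. In that case the determinant of the large block is $\kappa$ times the product of its pivots, up to sign. So the reduced system is an isometric isomorphism on the unknowns. The discarded terms form an operator of norm less than $1$, and the claim follows.

**Step 3: proof of (2).** Put $m=m_2+(p+1)j$. Take $g_m=1$ and all other data zero. For $m'\le m_1$, the solution has $v(g_{m'})\ge\eta_1(m)-\eta_1(m')\ge1$. Thus $g\in\mathcal E^\dagger$ and $g\equiv u^m\pmod p$.

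Since $\mathsf H$ is injective, $\rho$ is the principal part of $Vg$. It vanishes for $m'\le m_1$. For $m'\ge m_2$, the monotonicity of $\sigma$ gives
$$v(\rho_{m'})\ge\eta_1(m)-\eta_3(m_2)\ge j+i(m_2)-\chi(m_2)+\tau.$$

**Step 4: proof of (1).** Put $m=m_1-(p+1)j$. Let $n\ge1$, and let $g\in\mathcal N_n$ be supported on $\mathcal B$ with reduction of order $m$. Changing $g$ modulo $p^n$, we may assume $g\in\mathcal E^\dagger$.

Both $\phi/u^p$ and $\lambda/u$ are $\equiv1\pmod p$ and $\approx1$. So, on series supported in $pm'<k$, the map $(g_{m'})\mapsto(\rho_{m'})_{pm'<k}$ is the identity plus a contraction, both in weight $0$ and in weight $prm'$. Subtracting an element of $p^n\mathcal E^\dagger$, we may therefore assume that $\rho_{m'}=0$ for $pm'<k$.

The four sequences attached to $g$ lie in the spaces of Step 2, since the weights on $G$ and $z$ differ from $\eta_1$ and $\eta_2$ by bounded functions. The data have valuation at least $\min\{\eta_1(m_2),\,n+\eta_3(m_1)\}$. The unknown $g_m$ is a unit, and $\eta_1(m)<\eta_1(m_2)$. Hence
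$$n\le\eta_1(m)-\eta_3(m_1)\le i(m_1)-\chi(m_1)+\tau-j.\qquad∎$$

### 3.4. Proof of Theorem 3.0.1

By Lemma 3.1.2, all defective pairs have the same $a$. A class $\mathcal B$ contains at most one defective pair, and that pair is a cut. If it exists, let $m_*$ be its larger element. Otherwise put $\chi=0$. In either case,
$$(h+\chi)(m)\le(h+\chi)(m')\quad\text{for every admissible pair in }\mathcal B.\tag{3.4.1}$$

**The condition on $\kappa$.** Let $p=3$, and let $(m_1,m_2)$ be a defective cut. Then $a$ is the only multiple of $3$ in $(m_1,m_1+4]$, so $m_1$ is $a-3$ or $a-2$. We have $m_2-i(m_2)=3a/4$, whence
$$\kappa=1+2(m_1+k)\frac{(m_1+1)(m_1+2)(m_1+3)(m_1+4)}a.$$
Note that $k\equiv w(a)\pmod3$. If $m_1=a-3$, then $0\le w(a)\le3$ and $\kappa\equiv1+w(a)$. If $m_1=a-2$, then $-1\le w(a)\le2$ and $\kappa\equiv2w(a)$. So $\kappa$ is a unit unless $(m_1,w(a))$ is $(a-3,2)$ or $(a-2,0)$.

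In these two cases $k$ has type I, and $\nu$ is $a$ or $a-1$ respectively. Thus $m_1<\nu<m_2$, and (3.1.1) gives $e(m_1)+1=n_k=e(m_2)-1$. Apply Proposition 3.3.1 with $\tau=h(m_1)$ to the neighbouring cuts $(m_2,m_2+4)$ and $(m_1-4,m_1)$, taking $j\ge1$. In this class we obtain $d(m)\le n_k$ for $m\le m_1$, and $d(m)\ge n_k$ for $m\ge m_2$. This is what the theorem requires, so we now leave such classes aside.

**General bounds.** Let $(m_1,m_2)$ be an admissible cut. Take the smallest and the largest possible $\tau$ in Proposition 3.3.1. As $\chi$ is non-decreasing, we obtain, within $\mathcal B$,
$$d(m)\le i(m_1)+\max_{m''\le m_1}h(m'')\quad\text{for }m\le m_1,\tag{3.4.2}$$
$$d(m)\ge i(m_2)+\min_{m''\ge m_2}h(m'')\quad\text{for }m\ge m_2.\tag{3.4.3}$$
If $pm_2<k$, the second bound is trivial.

If $1\le w(m)\le p$, then (3.4.1) lets us take $\tau=(h+\chi)(m)$ for both cuts containing $m$. Hence
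$$d(m)=e(m)\quad\text{if }1\le w(m)\le p.\tag{3.4.4}$$

**Types I and II, upper bound.** Let $\nu-p\le m_1\le\nu$ and $m''\le m_1$ in its class. If $(m'',\nu)$ is not defective, then $i(m_1)+h(m'')\le e(\nu)$.

If it is defective, then $a=\nu$ and $\nu-p\le m''\le\nu-2$. So $m''=m_1$ and $i(m_1)<i(\nu)$, and the same inequality holds. By (3.4.2), $d(m)\le n_k$ for all $m\le\nu$.

**Types I and II, lower bound.** We have $d(\nu)=n_k$ by (3.4.4). Let $\nu+1\le m_2\le\nu+p+1$ and $m''\ge m_2$ in its class.

Suppose $(\nu,m'')$ is not defective. Then $i(m_2)+h(m'')\ge e(\nu)$. In type II this is strict, because $p+1$ does not divide $\nu+k=p(\nu+1)$, so that $i(\nu+1)>i(\nu)$.

Suppose $(\nu,m'')$ is defective. In type I we have $a=\nu+1$ and $\nu+2\le m''\le\nu+p$, so $m''=m_2$ and $i(m_2)>i(\nu)$. In type II we have $a=\nu+2$ and $m''=\nu+p+1=m_2$, so $i(m_2)=i(\nu)+p$. The same conclusions follow.

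By (3.4.3), $d(m)\ge n_k$ for all $m>\nu$, with strict inequality in type II.

**Type III.** Here $p+1\mid\nu+1$ and $p\nu\ge k$. By (3.1.1),
$$i(\nu-1)<i(\nu)=i(\nu+1)<i(\nu+2),\qquad h(\nu+1)=h(\nu)-1.$$
So (3.4.4) gives $d(\nu)=n_k+1$ and $d(\nu+1)=n_k$.

Any defective pair has $a=\nu+1$. Hence no pair $(m'',\nu)$ or $(\nu+1,m'')$ is defective. Applying (3.4.2) with $\nu-p-1\le m_1\le\nu-1$ gives $d(m)\le n_k$ for $m<\nu$. Applying (3.4.3) with $\nu+2\le m_2\le\nu+p+2$ gives $d(m)>n_k$ for $m\ge\nu+2$. Since $\Lambda_{n_k+1}$ is graded, the theorem follows. ∎

### 3.5. Passing to the Modular Curve

Put $\mathcal K_n=\{g\in\mathcal V/p^n:Vg\in M_k(W/p^n)\}$, and let $\overline{\mathcal K}_n$ be its image in $\mathcal V/p$. These modules are stable under the Hecke operators away from $p$.

**Proposition 3.5.1.** *Let $\Delta$ be a $p$-group of diamond operators acting freely on $X$. For $1\le n\le n_k$, the module $\overline{\mathcal K}_n$ is free over $\overline{\mathbf F}_p[\Delta]$. Moreover:*

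- *in type I, $\overline{\mathcal K}_{n_k+1}$ consists of forms with constant $q$-expansion;*
- *in type II, $\overline{\mathcal K}_{n_k+1}=M_1(\overline{\mathbf F}_p)$;*
- *in type III, $\overline{\mathcal K}_{n_k+1}=\{f\in M_p(\overline{\mathbf F}_p):T_pf\in A\,M_1(\overline{\mathbf F}_p)\}$.*

*Proof.* All direct sums below run over the supersingular points. Since $w(\nu)\ge2$, we have $H^1(X_{\overline{\mathbf F}_p},\omega^{w(\nu)})=0$. By Theorem 3.0.1, the map
$$\mathcal V/p\longrightarrow\bigoplus\overline{\mathbf F}_p((u))/\Lambda_n\tag{3.5.2}$$
is therefore onto for $n\le n_k$. We also have exact sequences
$$0\to\mathcal E/\mathcal N_{n-1}\xrightarrow{\ p\ }\mathcal E/\mathcal N_n\to\overline{\mathbf F}_p((u))/\Lambda_n\to0.$$
By induction, $\mathcal V\to\bigoplus\mathcal E/\mathcal N_n$ is onto for $n\le n_k$.

Let $n\le n_k+1$. Any lift to $\mathcal V$ of an element of the kernel of (3.5.2) can now be corrected by an element of $p\mathcal V$ so that all its expansions lie in $\mathcal N_n$. Thus $\overline{\mathcal K}_n$ is the kernel of (3.5.2). The three descriptions follow from Theorem 3.0.1 and Lemma 2.2.5.

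The ordinary locus is an affine $\Delta$-torsor over its quotient, so $\mathcal V/p$ is projective over $\overline{\mathbf F}_p[\Delta]$. The target of (3.5.2) is free, because $\Delta$ permutes its summands freely. For $n\le n_k$ the kernel is therefore projective, and hence free. ∎

## 4. Patching

Let $\bar r$ be semisimple, and use the notation of §2.4. Take $\psi$ to be the product of $\chi_{\rm cyc}^{k-1}$ and a Teichmüller character. Everything is then defined over $W(\mathbf F)$, so we may assume $\mathcal O=W(\mathbf F)$. Put $R=R_{\bar r}(k)$.

### 4.1. Setup

We use the Taylor--Wiles sets $Q_j$, the power series ring $S_\infty$ over $\mathcal O$, and the ultrapatching functor of [Bao, §3]. We write $\mathcal P$ for this functor with the framing variables included. It takes a sequence of $\mathcal O[\Delta_{Q_j}]$-modules with boundedly many generators to a finite $S_\infty$-module. It is right exact, and it sends free modules of a fixed rank to a free module of that rank.

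Our $\bar\rho$ has no vexing primes, so the patched deformation ring is $R_\infty=R[[x_1,\dots,x_g]]$. It surjects onto each framed algebra $\mathbb T^{p,\Box}_{Q_j}$. Under this map, the universal lift of $\bar r$ becomes the modular deformation restricted to $G_{\mathbf Q_p}$, up to conjugation and an unramified twist.

We quote the following from [Bao, Lemmas 2.4.1, 2.4.2 and 3.3.7(1)].

**Theorem 4.1.1 (Emerton, Bao).**

1. *The algebra $\mathbb T_Q$ is free over $\mathcal O[\Delta_Q]$, with coinvariants $\mathbb T_\varnothing$. The subalgebra $\mathbb T_Q^p$ is generated by the operators prime to $pN'$.*
2. *The natural maps give compatible isomorphisms $R_\infty\cong\mathcal P(\mathbb T^p_{Q_j})$ and $R_\infty[\alpha_p]\cong\mathcal P(\mathbb T_{Q_j})$. The latter ring is finite free over $S_\infty$.*

The injectivity in (2) rests on the modularity theorems of Kisin [Ki2], completed in [Pa, HT, Tu]. By right exactness,
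$$C_\infty:=R_\infty[\alpha_p]/R_\infty\cong\mathcal P(C_{Q_j}).$$
By (1), each $C_{Q_j}$ surjects onto $C_\varnothing$, and hence so does $C_\infty$.

### 4.2. Patching the Layers

By the $q$-expansion pairing and §2.1, the operator $V$ identifies $(\mathcal K_n)_{\mathfrak m}$ with $\mathrm{Hom}_{\mathcal O}(C_Q,W/p^n)$. Hence, compatibly with the Hecke operators away from $p$,
$$(\overline{\mathcal K}_n)_{\mathfrak m}\cong\mathrm{Hom}_{\mathbf F}\big(p^{n-1}C_Q/p^nC_Q,\ \overline{\mathbf F}_p\big).\tag{4.2.1}$$

**Proposition 4.2.2.** *The $S_\infty$-module $C_\infty/p^{n_k}$ has projective dimension at most $1$.*

*Proof.* Let $n\le n_k$. The left side of (4.2.1) is a direct summand of $\overline{\mathcal K}_n$. So by Proposition 3.5.1, the layer $p^{n-1}C_Q/p^nC_Q$ is free over $\mathbf F[\Delta_Q]$. Its rank is at most the rank of $\mathbb T_\varnothing$.

Lifting bases of the layers presents $C_Q/p^{n_k}$ by a square triangular matrix over $\mathcal O[\Delta_Q]$, of bounded size, with every diagonal entry equal to $p$. Applying $\mathcal P$ gives a presentation of $C_\infty/p^{n_k}$ by a matrix of the same shape over $S_\infty$. Such a matrix is injective. ∎

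**Proposition 4.2.3.** *We have $p^{n_k}C_\infty\neq0$ if and only if $(\bar r,k)$ is exceptional. In that case, $p^{n_k}C_\infty$ is supported over a closed subset of $\operatorname{Spec}R/p$ of dimension at most $3$. For unramified $\bar r$, this subset can be taken to be the unramified locus.*

*Proof.* Combine Proposition 3.5.1 with (F1) and (F2). As a module over the Hecke operators away from $p$, the space $(\overline{\mathcal K}_{n_k+1})_{\mathfrak m}$ is:

- zero, if $(\bar r,k)$ is not exceptional;
- isomorphic to $M_1(\overline{\mathbf F}_p)_{\mathfrak m}$, if $\bar r$ is unramified;
- the kernel of $T_p$ on $M_p(\overline{\mathbf F}_p)_{\mathfrak m}$, in the second exceptional case.

In type I we use that $\mathfrak m$ is non-Eisenstein. For unramified $\bar r$ in type III, we use that $T_p$ is bijective on $M_p(\overline{\mathbf F}_p)_{\mathfrak m}$.

In the non-exceptional case, (4.2.1) and Nakayama's lemma give $p^{n_k}C_Q=0$ for all $Q$. Hence $p^{n_k}C_\infty=0$. In the exceptional cases, (F2) and (F3) give $p^{n_k}C_\varnothing\ne0$. Hence $p^{n_k}C_\infty\ne0$.

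To bound the support, we define an ideal $I\subset R$ containing $p$.

- For unramified $\bar r$, let $I$ cut out the unramified lifts in characteristic $p$. Such a lift is one matrix of fixed determinant, so $\dim R/I\le3$.
- In the other case, $R_{\bar r}(p)=\mathcal O[[y_1,y_2,y_3,\alpha_p]]$ by Fontaine–Laffaille theory [Bao, Example 2.3.14]. Both $R/p$ and $R_{\bar r}(p)/(p,\alpha_p)$ are quotients of the fixed-determinant lifting ring modulo $p$. Let $I$ cut out the intersection of the two loci. Again $\dim R/I\le3$.

The ideal $I$ kills the framed module $p^{n_k}C_{Q_j}/p^{n_k+1}C_{Q_j}$ for every $j$. In the first case this is (F1). In the second, the Hecke action factors through the weight $p$ Hecke algebra modulo $(p,T_p)$, and $\alpha_p$ acts in weight $p$ as $T_p$ up to a unit.

So $I$ kills $p^{n_k}C_\infty/p^{n_k+1}C_\infty$. This module has the same support as $p^{n_k}C_\infty$, since a power of $p$ kills $C_\infty$. ∎

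## 5. Applications

### 5.1. Semisimple Representations

*Proof of Theorem 1.1.3.* The ring $R'_\infty=R'[[x_1,\dots,x_g]]$ is the kernel of the surjection $R_\infty[\alpha_p]\to C_\infty/p^{n_k}$. By Theorem 4.1.1 and Proposition 4.2.2, it is finite free over $S_\infty$. So $R'_\infty$ and $R'$ are Cohen–Macaulay.

We have $R'_\infty/R_\infty=p^{n_k}C_\infty$. Proposition 4.2.3 therefore gives all the assertions about $R'/R$.

Finally, suppose that $(\bar r,k)$ is exceptional and $R$ is Cohen–Macaulay. Then $R_\infty$ is free over $S_\infty$, of the same rank as $R'_\infty$. The nonzero module $R'_\infty/R_\infty$ is then supported on the zero locus of a determinant, which has codimension one. But we have shown that its support has codimension at least two. ∎

### 5.2. Removing the Semisimplicity Assumption

Let $\mathcal X$ be the special fiber of the crystalline Emerton–Gee stack with weights $\{0,k-1\}$. By [EG, Proposition 4.8.10, Theorem 4.8.12], it is an algebraic stack of finite type over $\mathbf F$, closed in the stack of étale $(\varphi,\Gamma)$-modules. Its $\overline{\mathbf F}_p$-points are the representations with a crystalline lift of these weights. A versal ring at $\bar r$ is the special fiber of the crystalline lifting ring without fixed determinant. As $p$ is odd, this ring is $(R_{\bar r}(k)/\varpi)[[z]]$.

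Let $\mathcal Z\subseteq\mathcal X$ be the reduced closed substack where $\mathcal X$ is not Cohen–Macaulay. The formation of this locus commutes with smooth maps, with completion of algebras of finite type, and with adjoining formal variables. So $\mathcal Z$ pulls back to the non-Cohen–Macaulay locus of each versal ring. In particular, $\bar r\in\mathcal Z$ if and only if $R_{\bar r}(k)$ is not Cohen–Macaulay.

*Proof of Theorem 1.1.2.* Theorem 1.1.3 covers semisimple $\bar r$. So let
$$\bar r=\begin{pmatrix}\chi_1&b\\0&\chi_2\end{pmatrix}$$
be non-split. We must show that $\bar r\in\mathcal Z$ exactly when $\bar r$ is unramified.

Suppose $\bar r\in\mathcal Z$. Multiplying the extension class of its $(\varphi,\Gamma)$-module by a variable $y$ gives a family over $\mathbf A^1$. Its fibers at $y\ne0$ are isomorphic to $\bar r$, so the whole family factors through $\mathcal Z$. The fiber $\bar r^{\rm ss}$ at $y=0$ is thus exceptional and reducible, hence unramified.

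The completion of the family at $0$ is the lift
$$\begin{pmatrix}\chi_1&yb\\0&\chi_2\end{pmatrix}$$
over $\mathbf F[[y]]$. It lies in the non-Cohen–Macaulay locus of $R=R_{\bar r^{\rm ss}}(k)$, and therefore in the support of $R'/R$. By Theorem 1.1.3(2) it is unramified. So $b|_{I_p}=0$, and $\bar r$ is unramified.

Conversely, suppose $\bar r$ is unramified. Then $k\equiv1\pmod{p-1}$, since $\psi$ lifts $\det\bar r$. For a suitable $c$, the representation $\bar r$ is the fiber at $y=c$ of the family of $(\varphi,\Gamma)$-modules over $\mathbf G_m$ having a $\Gamma$-fixed basis in which
$$\varphi=\begin{pmatrix}c&1\\0&y\end{pmatrix}.$$
Every other fiber is semisimple and unramified, so it lies in $\mathcal Z$. As $\mathcal Z$ is closed, $\bar r\in\mathcal Z$. ∎
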